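\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\jD}{\langle D\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The remainder in Weyl's law for sloshing and Steklov eigenvalues of polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the remainder in the two-term Weyl law for the sloshing and Steklov problems on three-dimensional polyhedra. For sloshing in a Lipschitz polyhedral container, with any shape of free surface and any slopes of the walls, we obtain $O(\sigma^{2/3+\eps})$. Up to $\eps$, this is the classical bound in the Gauss circle problem. For the Steklov problem, in which waves split at the edges, we obtain a power saving whenever the faces have rational angles, with exponent $2/3+\eps$ for the regular tetrahedron, octahedron and icosahedron. On every Lipschitz polyhedron the remainder is $O(\sigma/\log\sigma)$. The second term is an explicit function of the dihedral angles. In particular, the asymptotics conjectured by Mayrand, Sen\'ecal and St-Amant for a triangular prism hold with a power saving.
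\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Steklov and sloshing problems}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain whose boundary is split into parts $\Gamma_S\neq\emptyset$, $\Gamma_N$ and $\Gamma_D$. We study the eigenvalue problem
\begin{equation}\label{eq:problem}
\begin{cases}
\Delta u=0&\text{in }\Omega,\\
\partial_\nu u=\sigma u&\text{on }\Gamma_S,\\
\partial_\nu u=0\text{ on }\Gamma_N,\quad u=0&\text{on }\Gamma_D.
\end{cases}
\end{equation}
For $\Gamma_S=\partial\Omega$ this is the Steklov problem. For horizontal $\Gamma_S$ and empty $\Gamma_D$ it is the sloshing problem, which governs small oscillations of a liquid with free surface $\Gamma_S$. The spectrum is discrete. The number $N(\sigma)$ of eigenvalues smaller than $\sigma$ is asymptotic to $|\Gamma_S|\sigma^2/4\pi$; see \cite{Ag,Ro}.

\subsection{Our problem}
From now on $\Omega$ is a Lipschitz polyhedron, not necessarily convex. Its faces are Lipschitz polygons that meet along whole edges, and adjacent faces may be coplanar. Each face carries one of the three boundary conditions. For $0<\alpha<2\pi$ put
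\begin{equation}\label{eq:kappa}
\kappa_N(\alpha)=\frac1{2\pi}\int_0^\infty\Big(\frac{\tanh\pi s}{\tanh\alpha s}-1\Big)ds,\qquad
\kappa_D(\alpha)=\frac1{2\pi}\int_0^\infty(\tanh\pi s\tanh\alpha s-1)\,ds.
\end{equation}
Let $e$ be an edge of a Steklov face, with length $|e|$ and interior dihedral angle $\alpha$. According as the other face at $e$ is a Neumann, Dirichlet or Steklov face, set
\begin{equation}\label{eq:kappae}
\kappa_e=\kappa_N(\alpha),\qquad \kappa_e=\kappa_D(\alpha),\qquad\text{or}\qquad \kappa_e=\kappa_N(\alpha/2)+\kappa_D(\alpha/2).
\end{equation}
Our aim is to bound
\[
\cR(\sigma)=N(\sigma)-\frac{|\Gamma_S|}{4\pi}\sigma^2-\sigma\sum_e\kappa_e|e|.
\]

\subsection{Motivation}
In the plane, the effect of corners on sloshing and Steklov eigenvalues was determined by Levitin, Parnovski, Polterovich and Sher \cite{LPPS1,LPPS2}; see \cite{GMW} for a recent scattering approach. In three dimensions, Girouard, Lagac\'e, Polterovich and Savo \cite{GLPS} obtained a two-term law with a power saving for cuboids, by separating variables and counting lattice points. Mayrand, Sen\'ecal and St-Amant \cite{MSS} considered sloshing in a triangular prism with angles of the form $\pi/2q$. They constructed edge wave and surface wave quasimodes and reduced their count to a perturbed circle problem. This gave a lower bound for $N(\sigma)$, and they conjectured that it is accurate up to $o(\sigma)$.

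Less is known when variables do not separate. Ivrii \cite{Iv} gave a one-term law with remainder $O(\sigma)$ for domains with edges. He also gave a two-term law when all edges are reentrant and a nonperiodicity condition holds. Park \cite{Pa} recently obtained $\cR(\sigma)=o(\sigma)$ for the Steklov problem on the regular tetrahedron, and computed the coefficient of a convex edge between two Steklov faces. We know of no published rate for $\cR(\sigma)/\sigma$ on a polyhedron where variables do not separate. The question is whether the small remainders produced by lattice counting persist when there is no lattice to count.

\subsection{Main results}
For the sloshing problem they always do.

\begin{thm}\label{thm:slosh}
Suppose that no two Steklov faces share an edge. Then $\cR(\sigma)=O(\sigma^{2/3+\eps})$ for every $\eps>0$.
\end{thm}

For a cube with one Steklov face, $\cR$ is essentially the error term in the circle problem. There $2/3$ is Sierpi\'nski's exponent \cite{Sie}, and no exponent below $1/2$ is possible \cite{Ha}. Theorem~\ref{thm:slosh} needs no arithmetic or dynamical hypothesis.

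\begin{cor}\label{cor:prism}
Consider sloshing in a triangular prism with an $L\times M$ free surface, vertical ends, and arbitrary angles $\alpha,\beta$ along the two sides of length $M$. Then
\[
N(\sigma)=\frac{LM}{4\pi}\sigma^2+\Big(\frac L{2\pi}+M\kappa_N(\alpha)+M\kappa_N(\beta)\Big)\sigma+O(\sigma^{2/3+\eps}).
\]
In particular, Conjecture 1.9 of \cite{MSS} is true.
\end{cor}

When Steklov faces are adjacent, a wave that reaches their common edge is partly reflected and partly transmitted. The number of rays then grows exponentially with their length.

\begin{defi}
The polyhedron is \emph{rational} if, for some integer $q$, any two sides of the same Steklov face make an angle in $\frac\pi q\Z$. Place each Steklov face in $\R^2$ in every way for which its sides make angles in $\frac\pi q\Z$ with a fixed axis. The differences of vertices of a placed face, taken over all placed faces, generate a subgroup of $\R^2$ of finite rank $k\ge2$. We call $k$ the \emph{rank}.
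\end{defi}

This definition puts no condition on the dihedral angles.

\begin{thm}\label{thm:rational}
On a rational polyhedron of rank $k$, we have $\cR(\sigma)=O\big(\sigma^{1-\frac1{3(k-1)}+\eps}\big)$ for every $\eps>0$.
\end{thm}

Polyhedra bounded by equilateral triangles of one size, or by squares of one size, have rank $2$. So the exponent is $2/3+\eps$ for four of the Platonic solids. For the dodecahedron it is $8/9+\eps$. Every polyhedron with regular faces has a power saving.

\begin{thm}\label{thm:all}
On every Lipschitz polyhedron, $\cR(\sigma)=O(\sigma/\log\sigma)$.
\end{thm}

\subsection{Our approach}
We view $N(\sigma)$ as the number of negative eigenvalues of a Robin Laplacian. This operator is local, but the energy $0$ is the threshold at which waves can enter the bulk. In Section~\ref{sec:local} we control the bulk and compute the contribution of a thin layer around the edges, which contains the edge waves. In Section~\ref{sec:packets} we follow surface waves through as many as $\sigma^{1/3-3\eps}$ collisions with edges. We use no explicit solution of the sloping beach problem. Instead we write its reflection coefficient in terms of a Herglotz function and show that few directions are close to a resonance. Section~\ref{sec:count} bounds the measure of the rays that we cannot use. Section~\ref{sec:kappa} computes the edge coefficients.

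Several ideas are borrowed. Tauberian arguments with a time proportional to the distance from the singular set go back to Seeley \cite{Se}. Branching billiards are treated in \cite{SV}, and long non-returning beams are used for Weyl remainders in \cite{CG}. The operator $\partial_y-1$ in Lemma~\ref{lem:bulk} is a classical device for water waves \cite{St}. The Kontorovich--Lebedev trace computation in Section~\ref{sec:kappa} is the one in \cite{Pa}.

\section{Local estimates and the contribution of the edges}\label{sec:local}

\subsection{Setting}
Fix $0<\eps<1/100$ and put
\[
\rho=\sigma^{1/3},\qquad X=\sigma^{1/3+\eps},\qquad W=\sigma^{2/3},\qquad R=\sigma^{2/3+3\eps},\qquad w=R/\sigma.
\]
Constants depend only on $\Omega$ and $\eps$. A quantity is \emph{negligible} if it is $O(\sigma^{-j})$ for every $j$.

Dilate $\Omega$ by $\sigma$. In Sections~\ref{sec:local} and~\ref{sec:packets} all geometry refers to the dilated polyhedron, except that $|e|$ keeps its original value. By the min-max principle, $N(\sigma)$ is the number of negative eigenvalues of the operator $H$ with form
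\[
\int|\nabla u|^2-\int_{\Gamma_S}|u|^2,\qquad u\in H^1,\quad u|_{\Gamma_D}=0.
\]
The same form defines the following model operators:
\begin{itemize}
\item the operators in the half-plane and the half-space;
\item $T$ in the sector $\Sigma_\alpha=\{-\alpha<\arg(x+iy)<0\}$, where $\Gamma_S$ is the positive $x$-axis and the other side is Neumann or Dirichlet;
\item $T_X$ in $\Sigma_\alpha\cap(-X,X)^2$, with the Neumann condition on the new sides;
\item $T-\partial_z^2$ in the wedge $\Sigma_\alpha\times\R$.
\end{itemize}
A wedge with two Steklov faces splits, by parity in its bisector, into a Neumann and a Dirichlet wedge of half the angle.

The statements below apply to $H$ and to these models, and $d\in\{2,3\}$ is the dimension. Fix $C_0\ge2$ so that all these operators are at least $1-C_0$. We use two standard facts \cite{Da,Ou,Si}. The wave equation has propagation speed at most one. The heat kernel is $O(t^{-d/2})$ for $t\le1$, and if the boundary term is removed from the form, this holds for $t$ up to the squared diameter.

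For a linear functional $\ell$, let $\mu_\ell(I)=\|\ell\circ\mathbf 1_I(H)\|^2$ be its spectral measure. Thus $\mu_\ell(I)^{1/2}$ is a seminorm in $\ell$. We write $\mu_P$ when $\ell$ is evaluation at $P$. The heat kernel bound gives
\begin{equation}\label{eq:heat}
\mu_P(-\infty,\delta]\lesssim(1+\delta)^{d/2},\qquad\delta\ge0.
\end{equation}
Put $s=\sqrt{E+C_0}$ and $s_0=\sqrt{C_0}$. Fix $M_0$ large in terms of $\eps$, and for $\tau\ge1$ let
\[
\|\mu\|_\tau=\int(1+\tau|s-s_0|)^{-M_0}\,d\mu(E).
\]

\begin{lem}\label{lem:taub}
Let $\mu,\mu'$ be two such spectral measures with $\int\cos(ts)\,d(\mu-\mu')=0$ for $|t|\le\tau$, in the sense of distributions. Then $\|\mu\|_\tau\lesssim\|\mu'\|_\tau$ and
\[
\Big|\int_{E<0}|E|^\beta\,d(\mu-\mu')\Big|\lesssim\tau^{-\beta}\|\mu'\|_\tau,\qquad\beta=0,\tfrac12.
\]
If the measures are finite and their cosine transforms differ by at most $\eta$ for $|t|\le\tau$, the same bounds hold with an additional term $C\tau\eta$.
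\end{lem}

\begin{proof}
Convolve $(1+|s|)^{-M_0}$ with a nonnegative Schwartz function whose Fourier transform is supported in $(-1,1)$. The result $\Phi$ is comparable to $(1+|s|)^{-M_0}$. Testing against $\Phi(\tau(s-s_0))+\Phi(\tau(s+s_0))$ gives the first bound.

Let $f(s)=(s_0^2-s^2)^\beta$ for $|s|<s_0$ and $f=0$ otherwise. Let $\phi$ be even, with $\hat\phi\in C_c^\infty(-1,1)$ equal to one near $0$. The function $f_\tau=f*\tau\phi(\tau\,\cdot)$ has the same integral for both measures. Moreover $|f-f_\tau|\lesssim\tau^{-\beta}(1+\tau|s-s_0|)^{-M_0}$ for $s\ge0$. This gives the second bound. The Fourier transforms of both test functions have $L^1$ norm $O(\tau)$, which gives the last statement.
\end{proof}

By finite propagation speed, the lemma applies whenever two domains and their boundary conditions coincide within distance $\tau$ of the support of $\ell$.

\subsection{The bulk}
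Let $\cE$ be the union of the closed edges of the Steklov faces. In the plane, $\cE$ is the set of endpoints of $\Gamma_S$. Put $D(P)=\dist(P,\cE)$ and $\jD=1+D$. Near a Steklov face we use coordinates $(x,y)$, with $x$ in the face and $y<0$ inside the domain.

Choose $c_1>0$ so small that, for $x\in\Gamma_S$, the domain meets $B(x,10c_1D(x))$ in a half-ball. The \emph{column} over $x$ is the segment $\{(x,y):-c_1D(x)<y\le0\}$. Columns are disjoint. A point $P$ in no column is at distance $\gtrsim D(P)$ from $\Gamma_S$. Define
\[
B_P(u)=u(P)-e^yu(x,0),\qquad\omega(P)=e^{2y}
\]
if $P=(x,y)$ is in a column, and $B_P(u)=u(P)$, $\omega(P)=0$ otherwise.

\begin{lem}\label{lem:bulk}
\textup{(i)} For $\delta\ge0$ we have $\mu_{B_P}(-\infty,\delta]\lesssim\jD^{-d}+\delta^{d/2}$.

\textup{(ii)} Suppose that $D=D(P)$ is large, $\lambda\ge0$, and $u$ satisfies $\Delta u=\lambda^2u$ and the boundary conditions within distance $D/2$ of $P$. Then $|B_P(u)|\lesssim e^{-c\lambda D}\|u\|_{L^2}$.
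\end{lem}

\begin{proof}
Fix an even function $0\le\phi\in C_c^\infty(-1,1)$ of integral one. Let $1\le l\le cD$ and $G(E)=\int\phi(t)\cos(lt\sqrt E)\,dt$. Suppose that $U(t)$ is even in $t$ and solves the wave equation, with the boundary conditions, within distance $D/2$ of $P$. We claim that $\bar U=\int\phi(t)U(lt)\,dt$ satisfies
\begin{equation}\label{eq:mean}
|B_P(\bar U)|\lesssim l^{-d/2}\|U(0)\|_{L^2}.
\end{equation}

If $P$ is in no column, finite propagation speed gives $\bar U(P)=(G(A)U(0))(P)$, where $A$ is the operator without the boundary term. The heat kernel bound for $A$ then gives \eqref{eq:mean}.

If $P=(x,y)$ is in a column, then $(\partial_y-1)U$ vanishes on $y=0$, so its odd extension solves the free wave equation. Along the column, $(\partial_y-1)\bar U$ is therefore the convolution of the odd extension of $(\partial_y-1)U(0)$ with a smooth radial kernel. This kernel is supported in a ball of radius $l$ and has $H^1$ norm $O(l^{-d/2})$. Integrate by parts in $y$. There is no boundary term, because the antisymmetrized kernel vanishes on $y=0$. We get $|(\partial_y-1)\bar U|\lesssim l^{-d/2}\|U(0)\|$ along the column. Now \eqref{eq:mean} follows from
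\[
B_P(\bar U)=-\int_y^0e^{y-y'}(\partial_y-1)\bar U(x,y')\,dy'.
\]

In (i) we may assume, by \eqref{eq:heat}, that $D$ is large and $\delta\le1$. Take $l=\min(cD,\delta^{-1/2})$, so that $G\ge1/2$ on $(-\infty,\delta]$. Any $u$ in the range of $\mathbf 1_{(-\infty,\delta]}(H)$ equals $G(H)u'$ with $\|u'\|\le2\|u\|$. Apply \eqref{eq:mean} to $U=\cos(t\sqrt H)u'$. For (ii), take $l=cD$ and $U=\cosh(\lambda t)u$, and use $G(-\lambda^2)\gtrsim e^{c\lambda D}$.
\end{proof}

Let $h(y)$ be the $L^2$-normalized product of $e^y$ with a smooth cutoff that equals one on $[-\rho/2,0]$ and vanishes for $y\le-\rho$. Then $h'(0)=h(0)$, and $h''-h$ and $h-\sqrt2e^y$ are $O(e^{-c\rho})$ in $L^2$. For $D(x)\ge\rho_1:=\rho/c_1$ put $\ell_x(u)=\int u(x,y)h(y)\,dy$. In dimension three define
\[
q(P)=\mu_P(-\infty,0),\qquad n(x)=\mu_{\ell_x}(-\infty,0).
\]
Lemma~\ref{lem:bulk} gives
\begin{equation}\label{eq:column}
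q\lesssim\omega+\jD^{-3},\qquad\int_{\text{column over }x}q\,dy=n(x)+O\big(D(x)^{-2}+e^{-c\rho}\big).
\end{equation}
For the second formula, split $u=e^yu(x,0)+B_P(u)$ on the column. The component orthogonal to $h$ has norm at most $\|B_P(u)\|_{L^2(dy)}+Ce^{-c\rho}|u(x,0)|$.

In the half-space and the half-plane, variables separate. The operator in $y$ has the eigenvalue $-1$, with eigenfunction $\sqrt2e^y$, and continuous spectrum $[0,\infty)$ with bounded generalized eigenfunctions. Hence
\begin{equation}\label{eq:half}
\|\mu_P\|_\tau+\|\mu_{\ell_x}\|_\tau\lesssim\tau^{-1},\qquad\text{and}\qquad n=\frac1{4\pi}+O(e^{-c\rho})\quad\text{if }d=3.
\end{equation}

\subsection{Sectors and wedges}
\begin{lem}\label{lem:window}
For $T$ and $T_X$, and $0\le\delta\le\delta'$,
\begin{equation}\label{eq:planar}
\mu_P[-\delta',\delta]\lesssim\omega\,(\delta'+\jD^{-1})+\jD^{-2}+\delta.
\end{equation}
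For the wedge $\Sigma_\alpha\times\R$, where $x$ now denotes the distance to the edge,
\begin{gather}
\|\mu_P\|_\tau\lesssim\tau^{-1/2}(\omega\jD^{-1}+\jD^{-2})+\omega\tau^{-1}+\tau^{-3/2},\qquad
\|\mu_{\ell_x}\|_\tau\lesssim\tau^{-1/2}x^{-1}+\tau^{-1},\label{eq:wedge}\\
n(x)=\frac1{4\pi}+O(x^{-3/2}+e^{-c\rho}).\label{eq:tail}
\end{gather}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:bulk}(i), to prove \eqref{eq:planar} it suffices to show $\mu_{(x,0)}[-\delta',\delta']\lesssim\delta'+\jD^{-1}$. If the right side is not small, this is \eqref{eq:heat}. Otherwise compare with the half-plane, using Lemma~\ref{lem:taub} with $\tau=\min(cD,1/\delta')$ and \eqref{eq:half}.

The spectral measures of the wedge and of $T$ are related by
\[
\mu_\ell(-\infty,E)=\frac1\pi\int(E-E')_+^{1/2}\,d\mu^T_\ell(E').
\]
For $\delta\le1$, sum \eqref{eq:planar} over dyadic $\delta'\in[\delta,2C_0]$ to get
\[
\mu_P[-\delta,\delta]\lesssim\sum_{\delta'}\frac{\delta}{\sqrt{\delta'}}\,\mu_P^T[-\delta',\delta]\lesssim\delta^{1/2}(\omega\jD^{-1}+\jD^{-2})+\omega\delta+\delta^{3/2}.
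\]
Together with \eqref{eq:heat}, this gives the first bound in \eqref{eq:wedge}. The second follows by Minkowski's inequality in $y$. For \eqref{eq:tail}, compare $T$ with the half-plane, using Lemma~\ref{lem:taub} with $\beta=1/2$ and $\tau=cx$.
\end{proof}

Let $U(Y)$ be the set of points of $\Sigma_\alpha$ with $|P|\le2Y$ that are not in a column over some $x\ge Y$. With $q$ the density of the wedge, put $F(Y)=\int_{U(Y)}q-Y/4\pi$. For $\rho_1\le Y\le Y'$, \eqref{eq:column} gives
\begin{equation}\label{eq:F}
F(Y')-F(Y)=\int_Y^{Y'}\Big(n-\frac1{4\pi}\Big)dx+O(Y^{-1}+Y'e^{-c\rho}).
\end{equation}
The function $F$ does not depend on $\rho$, and \eqref{eq:tail} and \eqref{eq:F} hold for any large $\rho$. Taking $\rho=c_1Y$ and $Y'\le2Y$, we see that $F$ has a limit $\tilde\kappa$, with
\begin{equation}\label{eq:limit}
F(Y)=\tilde\kappa+O(Y^{-1/2}).
\end{equation}
We write $\tilde\kappa_N(\alpha)$ or $\tilde\kappa_D(\alpha)$ for this limit and define $\tilde\kappa_e$ by the rule \eqref{eq:kappae}. In Section~\ref{sec:kappa} we show that the tildes can be dropped.

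\subsection{The layer around the edges}
\begin{prop}\label{prop:layer}
Let $\Theta:\Gamma_S\to[0,1]$ be measurable, with $\Theta=0$ where $D\le R$ and $\Theta=1$ where $D\ge CR$. Then
\[
N(\sigma)=\frac{\mathrm{Area}(\Gamma_S)}{4\pi}+\sigma\sum_e\tilde\kappa_e|e|+\int_{\Gamma_S}\Theta\Big(n-\frac1{4\pi}\Big)dx+O(R\log\sigma),
\]
where the area is that of the dilated faces.
\end{prop}

\begin{proof}
We have $N=\int q$. Let $U$ be the set of points with $D\le2\rho_1$ that are not in a column over a point with $D(x)\ge\rho_1$. By \eqref{eq:column},
\[
N=\int_Uq+\int_{D(x)\ge\rho_1}n\,dx+O(\sigma/\rho).
\]
It remains to show that
\begin{equation}\label{eq:layer}
\int_Uq-\frac{\mathrm{Area}\{D(x)<\rho_1\}}{4\pi}+\int_{D(x)\ge\rho_1}(1-\Theta)\Big(n-\frac1{4\pi}\Big)dx=\sigma\sum_e\tilde\kappa_e|e|+O(R\log\sigma).
\end{equation}
By \eqref{eq:column}, points within $C\rho$ of a vertex contribute $O(\rho^2)$, and we omit them.

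Along a side of a Steklov face use coordinates $x$ (normal) and $z$ (tangential). Let $r=r(z)$ be the distance to the nearer end of the side. For small $c$ the triangles $\{0<x<cr\}$ attached to the different sides are disjoint. Outside them, $D$ is comparable to the distance to the vertices. There Lemma~\ref{lem:taub} and \eqref{eq:half} give $|n-1/4\pi|\lesssim1/D$, so this part contributes $O(R)$.

In the triangles and in $U$, replace $n$ and $q$ by those of the wedge of the edge, using Lemma~\ref{lem:taub} with $\tau=cr$. If both faces are Steklov faces, then in each half of the wedge the spectral measures are the averages of those of the Neumann and Dirichlet wedges of angle $\alpha/2$. So \eqref{eq:wedge} applies in all cases. Integrating it over a cross-section, we find that the error is at most a constant times
\[
\int_\rho^{C\sigma}\Big(\frac{\log\sigma}{r^{1/2}}+\frac Rr+\frac{\rho^2}{r^{3/2}}\Big)dr\lesssim R\log\sigma.
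\]
After the replacement, the cross-section at $z$ contributes
\[
F(\rho_1)+\int_{\rho_1}^{cr}(1-\Theta)\Big(n-\frac1{4\pi}\Big)dx=\tilde\kappa+O\big(\rho^{-1}+\min(r,R)^{-1/2}\big),
\]
by \eqref{eq:tail}, \eqref{eq:F} and \eqref{eq:limit}. An edge between two Steklov faces is counted twice, each time with the average of $\tilde\kappa_N(\alpha/2)$ and $\tilde\kappa_D(\alpha/2)$. Integration in $z$ proves \eqref{eq:layer}.
\end{proof}

\section{Construction of wave packets}\label{sec:packets}

\subsection{Sloping beach problem}
We need the reflection coefficient of a surface wave with normal wave number $p\in(0,1)$. Its phase may vary rapidly near resonances, and the function $\Lambda$ below measures this. Let $\zeta(x)$ be a smooth cutoff that vanishes for $x\le X/5$ and equals one for $x\ge X/4$.

\begin{lem}\label{lem:beach}
For each sector operator $T$ there is a finite set $Z\subset[0,1]$, depending on $\sigma$ and containing $0$ and $1$, such that $\Lambda(p)=X+1/\dist(p,Z)$ has the following properties.

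\textup{(i)} $\displaystyle\int_0^{\pi/2}\min(\Lambda(\cos\vartheta),W)\,d\vartheta\lesssim X\log\sigma$.

\textup{(ii)} Suppose that $\Lambda(p_0)\le\sigma^{-2\eps}W$. On the disc $|p-p_0|\le c/\Lambda(p_0)$ there are holomorphic functions $S(p)$ and $\Phi_p$, the latter with values in the form domain of $T$ and supported in $|P|\le X$, such that
\[
|S(p)|\le e^{C\Lambda(p_0)|p-p_0|},\qquad\|\Phi_p\|_{H^1}\le\sigma^C.
\]
For real $p$ in this disc, the function
\[
\varphi_p=\Phi_p+\zeta(x)h(y)\big(e^{-ipx}+S(p)e^{ipx}\big)
\]
solves $T\varphi_p=(p^2-1)\varphi_p$ up to an error that is negligible in $H^{-1}$ on $\{|P|\le\sigma^2\}$.
\end{lem}

Here and below $H^{-1}$ is the dual of the form domain.

\begin{proof}
Let $f(u)=\int u(X,y)h(y)\,dy$, which is a bounded functional on the form domain of $T_X$. Put $u_E=(T_X-E)^{-1}f$. If $E_j,u_j$ are the eigenpairs of $T_X$, then
\[
m(E):=f(u_E)=\sum_j\frac{|f(u_j)|^2}{E_j-E}.
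\]
This function is non-real off the real axis and strictly increasing between its poles. Let $Z$ consist of $0$, $1$ and all $p\in[0,1]$ for which $p^2-1$ is an eigenvalue of $T_X$ or a zero of $m$.

(i) Integrating \eqref{eq:planar} over the domain shows that $T_X$ has $O(\log\sigma+\delta X)$ eigenvalues in $[-\delta,0]$. There is at most one zero of $m$ between consecutive eigenvalues. Writing the points of $Z$ as $\cos\vartheta_j$, we obtain $\#\{j:\vartheta_j\le t\}\lesssim\log\sigma+t^2X$. Since $|\cos\vartheta-\cos\vartheta_j|\gtrsim|\vartheta-\vartheta_j|(\vartheta+\vartheta_j)$, the integral in (i) is at most a constant times
\[
X+\sum_j\frac{\log\sigma}{\vartheta_j+W^{-1/2}}\lesssim X+(W^{1/2}\log\sigma+X)\log\sigma\lesssim X\log\sigma.
\]

(ii) Put $E=p^2-1$, $m=m(E)$ and $d_0=\dist(p_0,Z)$. Define
\[
S(p)=e^{-2ipX}\,\frac{pm-i}{pm+i},\qquad v_p=\frac{2p\,e^{-ipX}}{pm+i}\,u_E.
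\]
On the disc $|p-p_0|<d_0$ we have $\operatorname{Re}p>0$. So $m$ is non-real off the real diameter, and it has constant sign on that diameter. Thus one of $\pm m$ omits $(-\infty,0]$. The Schwarz lemma, applied to its square root, gives $|\arg(\pm pm)|\lesssim|p-p_0|/d_0$ for $|p-p_0|\le d_0/2$. On the smaller disc of the statement it follows that $|pm+i|^2\gtrsim1+|pm|^2$ and
\[
\Big|\frac{pm-i}{pm+i}\Big|^2=1-\frac{4\operatorname{Im}(pm)}{|pm+i|^2}\le1+\frac{C|p-p_0|}{d_0}.
\]
This proves the bound for $S$. The distance from $E$ to the spectrum of $T_X$ is $\gtrsim d_0^2$, so $\|v_p\|_{H^1}\le\sigma^C$.

Let $\chi$ be a cutoff equal to one for $|P|\le X/3$ and to zero for $|P|\ge X/2$. Set
\[
\Phi_p=\chi\cdot\big[v_p-\zeta h\,(e^{-ipx}+Se^{ipx})\big].
\]
Now let $p$ be real, and put $a(x)=\int u_E(x,y)h(y)\,dy$ for $X/5\le x\le X$. Test the equation for $u_E$ against products of $h(y)$ with functions of $x$. Up to negligible errors this gives $-a''=p^2a$, $a'(X)=1$ and $a(X)=m$. Solving, we find that $\int v_ph\,dy=e^{-ipx}+Se^{ipx}$ up to a negligible error.

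Since $1\in Z$, the number $\lambda=\sqrt{1-p^2}$ satisfies $\lambda\gtrsim d_0^{1/2}\ge\sigma^{\eps-1/3}$. Hence $\lambda X\gtrsim\sigma^{2\eps}$. By Lemma~\ref{lem:bulk}(ii), $B_P(v_p)$ is negligible for $X/4\le|P|\le3X/5$. The bracket in the definition of $\Phi_p$ is therefore negligible in $L^2$ on this annulus. It solves the equation there up to a negligible error, so by Caccioppoli's inequality it is negligible in $H^1$ on the support of $\nabla\chi$. Finally, $\varphi_p=\chi v_p+(1-\chi)\zeta h\,(e^{-ipx}+Se^{ipx})$, and the claim follows.
\end{proof}

At an edge between two Steklov faces we apply the lemma to the two sectors of angle $\alpha/2$ and let $\Lambda$ be the sum of their two functions. We average the even extension of the Neumann solution and the odd extension of the Dirichlet solution. This gives a wave that is incoming on one face only. The two outgoing amplitudes are obtained from the two incoming ones by the matrix
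\begin{equation}\label{eq:matrix}
\frac12\begin{pmatrix}S_N+S_D&S_N-S_D\\S_N-S_D&S_N+S_D\end{pmatrix},
\end{equation}
whose norm is $\max(|S_N|,|S_D|)$.

\subsection{Branching rays}
A \emph{branch} is a unit speed broken line in $\Gamma_S$. It is reflected at edges shared with other types of faces. At an edge between two Steklov faces it is either reflected or continued geodesically.

A \emph{chart} is a Steklov face $F$ together with an isometry $g$ of its plane onto $\R^2$. Its \emph{neighbours} across an edge $e$ are the one or two charts that agree with $g$ on $e$ and place a Steklov face adjacent to $e$ on the other side of $g(e)$. Given an initial vector $z=(x_0,\theta)$, identify the plane of its face with $\R^2$. Each branch then \emph{occupies} a sequence of neighbouring charts, in which it becomes the line $x_0+l\theta$.

Fix a large constant $K$ and assume $D(x_0)\ge2KR$. A branch has an \emph{encounter} each time its distance to $\cE$ falls to $3R$. As long as it stays $KR$ away from the vertices, it then sees only one edge: it moves towards that edge, hits it once, and moves away. The \emph{cost} of the encounter is $\Lambda(\cos\vartheta)$, where $\vartheta$ is the angle of incidence. A branch \emph{returns} when it is in the initial face, within $3R$ of $x_0$, with direction within $w^2$ of its initial direction.

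\begin{defi}\label{def:good}
Fix $L_*\in[1,1/w]$. Let $L(z)$ be the supremum of those $L\le L_*$ for which every branch of length $\sigma L$ issued from $(x_0,\theta)$ or $(x_0,-\theta)$
\begin{enumerate}
\item[(G1)] stays at distance at least $KR$ from the vertices;
\item[(G2)] does not return at any length in $[KR,\sigma L]$;
\item[(G3)] has total cost at most $\sigma^{-2\eps}W$.
\end{enumerate}
\end{defi}

Note that $L(z)\ge Kw$. We always choose $L_*$ so that the branches of length $\sigma L_*$ from a given $z$ occupy at most $\sigma^C$ charts. The number of branches may be much larger.

At each collision, evaluate the scattering coefficients at $p=\eta\cdot\mathbf n$. Here $\mathbf n$ is the unit normal to $g(e)$ with $\theta\cdot\mathbf n>0$, and $\eta\in\mathbb C^2$ is close to $\theta$. For a chart occupied at length $l$, define its \emph{amplitude} $A(\eta)$ as follows. Multiply the scattering coefficients along each branch that occupies this chart at length $l$, and sum over these branches.

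\begin{lem}\label{lem:amp}
For $l<\sigma L(z)$, all amplitudes are holomorphic and bounded by a constant for $|\eta-\theta|\le c\sigma^{2\eps}/W$.
\end{lem}

\begin{proof}
Holomorphy follows from Lemma~\ref{lem:beach} and (G3). For an occupied chart let $\Lambda^*$ be the largest total cost of the collisions on a branch leading to it, and put $\tilde A=e^{-C|\eta-\theta|\Lambda^*}A$.

Consider a collision with an edge $e$ between two Steklov faces. It involves at most two incoming charts, which agree on $e$, and two outgoing charts. An outgoing chart and the length $l$ determine the collision, so no other collision contributes to that chart at that length. The new value of $\Lambda^*$ is the cost of the collision plus the larger of the incoming values. By \eqref{eq:matrix} and Lemma~\ref{lem:beach}, the sum of $|\tilde A|^2$ over the charts involved does not increase. The same holds at the other edges.

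Hence $\sum|\tilde A|^2\le1$ at every length. Since $|\eta-\theta|\Lambda^*\le c$ by (G3), the lemma follows.
\end{proof}

\subsection{Surface wave packets}
Fix a real function $\gamma_0\in C_c^\infty(\{|x|<1\})$ with $L^2$ norm one. For $\xi\in\R^2$ let
\[
\psi=\psi_{x_0,\xi}=W^{-1}\gamma_0\Big(\frac{x-x_0}W\Big)e^{i\xi\cdot(x-x_0)}h(y).
\]
Let $\mu_\psi$ and $\mu_\psi^0$ be its spectral measures for $H$ and for the half-space.

\begin{prop}\label{prop:beam}
Suppose that $||\xi|-1|\le\sigma^\eps/W$, and let $z=(x_0,\xi/|\xi|)$. Then $\int\cos(ts)\,d(\mu_\psi-\mu^0_\psi)$ is negligible, uniformly for $|t|\le\sigma L(z)$.
\end{prop}

\begin{proof}
We construct an approximate solution of $(\partial_t^2+H+C_0)u=0$ for $0\le t\le\sigma L(z)$.

\emph{Free packets.} Up to a negligible error, $\psi=h(y)\int a(\eta)e^{i\eta\cdot(x-x_0)}d\eta$, where $a$ is supported in $|\eta-\xi|\le\sigma^\eps/W$ and $|\partial^\beta a|\lesssim W^{1+|\beta|}$. Put $s(\eta)=(|\eta|^2-1+C_0)^{1/2}$. To a chart $(F,g)$ with amplitude $A$ we associate
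\begin{equation}\label{eq:free}
h(y)\int a(\eta)A(\eta)\,e^{i\eta\cdot(g(x)-x_0)-its(\eta)}\,d\eta.
\end{equation}
This solves the equation in the half-space below $F$ up to a negligible error.

By Lemma~\ref{lem:amp} and Cauchy's estimates, $|\partial^\beta A|\lesssim W^{|\beta|}$ on the support of $a$. The same bounds hold for
\[
\exp\big(-it[s(\eta)-s(\xi)-(\eta-\xi)\cdot\nabla s(\xi)]\big),
\]
because $t\le\sigma/w=\sigma^{-3\eps}W^2$. Since $R=\sigma^{3\eps}W$, integration by parts shows that \eqref{eq:free} and its derivatives are negligible at distance more than $R/20$ from the \emph{centre} $g^{-1}(x_0+t\nabla s(\xi))$. The centre moves along the branch with speed $|\nabla s(\xi)|<1$.

\emph{Packets near an edge.} During an encounter use coordinates $(x,y,z')$ adapted to the edge, with origin $o$. Then $\eta\cdot(g(x,z')-g(o))=-px+p'z'$, where $p$ and $p'$ are the normal and tangential components of $\eta$. Replace \eqref{eq:free} by
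\begin{equation}\label{eq:near}
\int a(\eta)A(\eta)\,e^{i\eta\cdot(g(o)-x_0)+ip'z'-its(\eta)}\,\varphi_p(x,y)\,d\eta.
\end{equation}
By Lemma~\ref{lem:beach}, this solves the equation in the wedge up to a negligible error in $H^{-1}$. The formula involves only the line through the edge and the angle of incidence. By (G3) it is therefore available from the start of the encounter, even if the collision lies beyond the length under consideration.

The plane wave part of $\varphi_p$ gives $\zeta$ times the free packets of the incoming and outgoing charts. The centres of the outgoing packets are the mirror images of the incoming centre in the line of the edge. The part $\Phi_p$ satisfies $\|\partial_p^j\Phi_p\|_{H^1}\lesssim\sigma^CW^j$ by Cauchy's estimates. The same integration by parts shows that it contributes negligibly unless the point $z'$ of the edge is within $R/20$ of the centre.

It follows that \eqref{eq:near} is negligible at distance more than $R/4$ from the current position of the branches. Moreover, when that position is more than $R$ from the edge, \eqref{eq:near} differs negligibly from the incoming free packet before the collision, and from the sum of the outgoing free packets after it.

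\emph{Gluing.} Divide time into intervals of length $R/10$. On each interval use \eqref{eq:free} if the position at the start of the interval has $D>2R$, and \eqref{eq:near} otherwise. Multiply by a time-independent cutoff equal to one within $R/2$ of that position and supported within $R$ of it. For \eqref{eq:near} the cutoff is taken about the nearest point of the edge, with radii $3R$ and $4R$. By (G1), the polyhedron coincides with the relevant model wherever the resulting function is supported.

Branches that occupy the same chart at the same time have the same future, and the formulas are linear in $A$. So we use one term for each occupied chart, and there are only polynomially many terms and intervals. Their sum $u_\xi$ solves the equation up to a negligible error in $H^{-1}$. The jumps of its Cauchy data between intervals are negligible in $L^2\times H^{-1}$. By the energy estimate, $u_\xi$ differs negligibly in $L^2$ from the exact solution with the same initial data.

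Up to negligible errors, $u_\xi$ and $\overline{u_{-\xi}}$ have the same initial value $\psi$ and opposite initial velocities. Therefore their average is $\cos(t\sqrt{H+C_0})\psi$, up to a negligible error.

\emph{Conclusion.} While the distance travelled is at most $KR$, no encounter has occurred, and $u_\xi$ is also the solution in the half-space. Afterwards the half-space solution has negligible inner product with $\psi$. A term of $u_\xi$ whose support meets that of $\psi$ is a free packet in the initial face, centred within $3R$ of $x_0$. By (G2), its direction differs from $\xi/|\xi|$ by more than $w^2\gg\sigma^\eps/W$. Its frequency support is then disjoint from that of $a$, so its inner product with $\psi$ is negligible. The same argument applies to $-\xi$, and the cosine transforms are even in $t$.
\end{proof}

\section{Counting of eigenvalues}\label{sec:count}

\subsection{Reduction to a dynamical estimate}
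Let $\tilde\cR$ be $\cR$ with $\tilde\kappa_e$ in place of $\kappa_e$. Let $dz$ be the Liouville measure on the unit tangent vectors of the undilated Steklov faces. We restrict it to the vectors for which $L(z)$ is defined.

\begin{prop}\label{prop:reduce}
$\displaystyle|\tilde\cR(\sigma)|\lesssim R\log\sigma+\sigma\int\frac{dz}{L(z)}$.
\end{prop}

\begin{proof}
In each dilated face let $\Theta$ be the convolution of the indicator of $\{D\ge2KR\}$ with $W^{-2}\gamma_0(\cdot/W)^2$. Plancherel's theorem in $\xi$ and \eqref{eq:half} give, up to a negligible error,
\[
\int\Theta\Big(n-\frac1{4\pi}\Big)dx=\frac1{4\pi^2}\int_{D(x_0)\ge2KR}\int_{\R^2}(\mu_\psi-\mu_\psi^0)(-\infty,0)\,d\xi\,dx_0.
\]
Let $\hat\psi$ be the Fourier transform of $\psi$ in $x$. The measure $\mu^0_\psi$ is the image of $\|\hat\psi(\eta)\|^2d\eta$ under $\eta\mapsto|\eta|^2-1$, apart from a fraction $O(e^{-c\rho})$ located at energies at least $|\eta|^2$. Hence, for $W\le\tau\le\sigma^2$,
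\[
\|\mu_\psi^0\|_\tau\lesssim\frac W\tau\big(1+W||\xi|-1|\big)^{2-M_0}+e^{-c\rho}(1+|\xi|)^{-3}.
\]
If $||\xi|-1|>\sigma^\eps/W$, apply Lemma~\ref{lem:taub} with $\tau=W$, which finite propagation speed allows. For large $M_0$ these $\xi$ contribute $O(1)$. For the remaining $\xi$, Proposition~\ref{prop:beam} allows $\tau=\sigma L(z)$. Integration in $|\xi|$ then gives $O(1/\sigma L(z))$, and $dx_0\,d\theta=\sigma^2dz$. Proposition~\ref{prop:layer} completes the proof.
\end{proof}

For the rest of this section we work on the undilated polyhedron, so $R$ becomes $w$. If $\beta(L)$ is the measure of $\{L(z)<L\}$, then
\begin{equation}\label{eq:dyadic}
\int\frac{dz}{L(z)}\lesssim\frac1{L_*}+\sum_{L\text{ dyadic},\ Kw\le L\le L_*}\frac{\beta(L)}L.
\end{equation}

We record two facts about branches. First, a branch of length $L$ has $O(1+L)$ collisions. Indeed, near a vertex it unfolds to a segment, which subtends an angle at most $\pi$ at that vertex.

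Second, there is $c_0>0$ such that no branch $\gamma$ returns at a length $l\in[Kw,c_0]$. For small $c_0$, all edges met by such a branch lie on lines through one point $o$. The function $(\gamma-o)\cdot\gamma'$ has derivative one and does not jump at collisions. A return therefore forces $l\le3w+Cw^2$.

\subsection{Counting charts}
Let $G(j)$ be the number of charts that can be reached from an initial chart in at most $j$ steps. Let $G'(j)$ be the number of directions of their sides.

\begin{lem}\label{lem:charts}
For $Kw\le L\le1$ we have $\beta(L)\lesssim Lw\log\sigma$. For $L\ge1$,
\[
\beta(L)\lesssim G'(CL)\,Lw\log\sigma+\sum_{L'\text{ dyadic},\ 1\le L'\le L}G(CL')\,\frac w{L'}.
\]
\end{lem}

\begin{proof}
If (G1) fails, the line $x_0+l\theta$ passes within $Kw$ of the image of a vertex in some chart. For a given point, the set of $z$ for which this happens with $l\le L\le1$ has measure $O(Lw)$. For $l\in[L',2L']$ with $L'\ge1$, it has measure $O(w/L')$.

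If (G2) fails at a length $l\in[L',2L']$, then $L'\gtrsim c_0$ and $|x_0+l\theta-g(x_0)|\le3w$ for some chart $g$ of the initial face. Given $x_0$ and $g$, this confines $\theta$ to an arc of length $O(w/L')$.

If (G3) fails, then one of the $O(1+L)$ encounters of some branch costs $\gtrsim\sigma^{-2\eps}W/(1+L)$. The cost depends only on the edge and on the angle between $\theta$ and its image in the chart. By Lemma~\ref{lem:beach}(i) and Markov's inequality, each direction of a side excludes a set of $\theta$ of measure
\[
\lesssim(1+L)\,\sigma^{2\eps}XW^{-1}\log\sigma=(1+L)\,w\log\sigma.
\]
When $L\le1$, an encounter also requires $x_0$ to be within $O(L)$ of an edge, which gives the additional factor $L$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:rational} and \ref{thm:all}, with $\tilde\cR$ in place of $\cR$]
We always have $G'(j)\lesssim G(j)\le e^{Cj}$. Take $L_*=c\log\sigma$ with $c$ so small that $G(CL_*)\le\sigma^{1/10}$. By Lemma~\ref{lem:charts}, the sum in \eqref{eq:dyadic} is $O(\sigma^{-1/10})$. Proposition~\ref{prop:reduce} then gives $\tilde\cR=O(\sigma/\log\sigma)$.

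In the rational case, all sides of reachable charts make angles in $\frac\pi q\Z$ with a fixed axis. So $G'$ is bounded, and the linear parts of the charts lie in a finite set. A chart is determined by its face, its linear part and the image of one vertex. After $j$ steps this image differs from a fixed point by an element of word length $O(j)$ in a free abelian group of rank $k$. Thus $G(j)\lesssim j^k$, and $\beta(L)\lesssim L^{k-1}w\log\sigma$ for $L\ge1$. With $L_*=w^{-1/(k-1)}$, the right side of \eqref{eq:dyadic} is $O(w^{1/(k-1)}\log^2\sigma)$. Since $w=\sigma^{-1/3+3\eps}$ and $\eps$ is arbitrary, the result follows.
\end{proof}

\subsection{Counting returns in one face}
Under the hypothesis of Theorem~\ref{thm:slosh}, branches are ordinary billiard trajectories in one face. The number $G(j)$ may still grow exponentially, so we need a different argument. The idea is that a returning trajectory repeats its closest approach to the vertices, and that a slight tilt destroys this coincidence.

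\begin{lem}\label{lem:billiard}
In a polygonal billiard, for $c_0\le L\le1/w$, the set of $z$ whose trajectory returns at some length in $[L,2L]$ has measure $O(Lw\log(1/w))$.
\end{lem}

\begin{proof}
Glue two copies of the polygon along the boundary. Trajectories become geodesics $\gamma$ on a surface that is flat outside the set $V$ of vertices. Let $\delta(l)$ be the distance on this surface from $\gamma(l)$ to $V$. The open disc of radius $\delta(l)$ about $\gamma(l)$ is an immersed Euclidean disc.

Fix large constants $A\ll B\ll B'$ that depend only on the polygon. Discard the trajectories with $\delta(l)\le B'w$ for some $|l|\le AL$. By invariance of the Liouville measure, they have measure $O(Lw)$.

Suppose that a remaining trajectory returns at length $t\in[L,2L]$. Up to exchanging the two copies, $\gamma(\cdot)$ and $\gamma(t+\cdot)$ start within $3w$ of each other, at an angle at most $w^2\le w/L$. Therefore
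\[
|\delta(l+t)-\delta(l)|\le(A+3)w,\qquad|l|\le AL.
\]
Translating a minimum point of $\delta$ on $[-AL,AL]$ by multiples of $t$, we find $l_1\in[0,t]$ with $\delta(l_1)\le\min\delta+Bw$.

Let $v$ be a vertex nearest to $\gamma(l_1)$. Let $\gamma(l_0)$ be the foot of the perpendicular from $v$ to $\gamma$, and let $b$ be the length of this perpendicular. The foot lies in the Euclidean disc about $\gamma(l_1)$. Hence $|l_0|\le AL/2$ and $\min\delta\le\delta(l_0)\le b\le\delta(l_1)$. With $l_0$ as the new origin,
\begin{equation}\label{eq:twice}
\delta(l)\ge b-Bw\quad\text{for }0\le l\le4L,\qquad\delta(t)\le b+Bw\quad\text{for some }t\in[L,2L].
\end{equation}
The new initial vector is determined by $v$, by $b\in[B'w,C]$, by the angle $\vartheta$ at which the perpendicular leaves $v$, and by an orientation. In these coordinates the Liouville measure is $dl_0\,db\,d\vartheta$. It thus suffices to show that, for fixed $v$, $b$ and orientation, the set of $\vartheta$ satisfying \eqref{eq:twice} has measure $O(w/b)$.

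For such a $\vartheta$, let $v'$ be a vertex nearest to $\gamma(t)$. By \eqref{eq:twice}, the foot of the perpendicular from $v'$ is within $2\sqrt{Bbw}$ of $\gamma(t)$, and the length $b'$ of this perpendicular is within $Bw$ of $b$. Divide the angles $\vartheta$ into two classes, according to the side of $\gamma$ on which $v'$ lies.

Rotate the trajectory about $v$, towards $v'$, by an angle $\eta\in[6Bw/L,\,cb/L]$. For small $c$, this rotation takes place in a flat region, for two reasons. Up to length $4L$ the trajectory moves by at most $b/10$. Also, outside a fixed small neighbourhood of $v$, the perpendicular from $v$ is at distance $\gtrsim1$ from $V$, because $\delta(0)\ge b-Bw$. The rotated trajectory passes $v'$ at distance at most
\[
b'-\eta L/2<b-Bw,
\]
so it violates \eqref{eq:twice}.

Two angles in the same class therefore differ by less than $6Bw/L$ or by more than $cb/L$. Each class has measure $O\big((L/b)(w/L)\big)=O(w/b)$.
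\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slosh}, with $\tilde\cR$ in place of $\cR$]
Take $L_*=1/w$. A trajectory of length $L$ occupies $O(1+L)$ charts. The Liouville measure is invariant under the billiard flow, and its flux through the circles of radius $Kw$ about the vertices is $O(w)$. So (G1) fails on a set of measure $O(Lw)$. By Lemma~\ref{lem:billiard}, summed dyadically, (G2) fails on a set of measure $O(Lw\log\sigma)$.

Encounters occur on segments parallel to the sides, and the flux density through these segments is $\cos\vartheta\,d\vartheta$ per unit length. By Lemma~\ref{lem:beach}(i), the sum of $\min(\Lambda,W)$ over the encounters up to length $L$ has integral $O(LX\log\sigma)$ with respect to $dz$. By Markov's inequality, (G3) fails on a set of measure $O(Lw\log\sigma)$.

Hence $\beta(L)\lesssim Lw\log\sigma$. Proposition~\ref{prop:reduce} and \eqref{eq:dyadic} give $\tilde\cR=O(\sigma^{2/3+3\eps}\log^2\sigma)$.
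\end{proof}

\section{Explicit computation of the edge coefficients}\label{sec:kappa}

\subsection{Arbitrary angles}
The following proposition completes the proofs of the three theorems.

\begin{prop}
We have $\tilde\kappa_N=\kappa_N$ and $\tilde\kappa_D=\kappa_D$.
\end{prop}

\begin{proof}
Apply the results above to a cube with one Steklov face and four Neumann, or four Dirichlet, faces adjacent to it. Separation of variables and the circle problem give $\tilde\kappa_N(\pi/2)=1/4\pi$ and $\tilde\kappa_D(\pi/2)=-1/4\pi$. These values agree with \eqref{eq:kappa}. Fix one type of wall. It remains to compute $\tilde\kappa(\alpha)-\tilde\kappa(\pi/2)$.

Let $G_\alpha$ be the Neumann-to-Dirichlet operator of $1-\Delta$ in $\Sigma_\alpha$, acting on $L^2(0,\infty)$. It is bounded, nonnegative and injective. The Kontorovich--Lebedev transform gives its kernel:
\[
G_\alpha(x,x')=\frac2{\pi^2}\int_0^\infty\sinh(\pi s)\,j_\alpha(s)K_{is}(x)K_{is}(x')\,ds.
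\]
Here $j_\alpha(s)=\coth\alpha s$ for a Neumann wall and $j_\alpha(s)=\tanh\alpha s$ for a Dirichlet wall. Since $\int_0^\infty K_{is}(x)^2dx=\pi^2/(4\cosh\pi s)$, the operator $B=G_\alpha-G_{\pi/2}$ is of trace class (compare \cite[Section 3]{Pa}), and
\[
\Tr B=\frac12\int_0^\infty\tanh(\pi s)\,(j_\alpha-j_{\pi/2})\,ds=\pi\big(\kappa(\alpha)-\kappa(\pi/2)\big).
\]

Consider the prism $(\Sigma_\alpha\cap(-2,2)^2)\times(0,\pi)$ with Steklov face $(0,1)\times\{0\}\times(0,\pi)$. Put the given condition on the sloping wall, the Dirichlet condition on the two ends, and the Neumann condition elsewhere. Primes will refer to the same prism with angle $\pi/2$. By what we have proved,
\begin{equation}\label{eq:log}
\int_0^\sigma\frac{N(t)-N'(t)}{t^2}\,dt=\pi\big(\tilde\kappa(\alpha)-\tilde\kappa(\pi/2)\big)\log\sigma+O(1).
\end{equation}

Separate the factor $\sin nz$ and dilate by $n$. The eigenvalues of the prism are the numbers $n/\lambda$, where $n\ge1$ and $\lambda$ is an eigenvalue of $A_n$. Here $A_n$ is the Neumann-to-Dirichlet operator of $1-\Delta$ on $L^2(0,n)$ for the dilated cross-section. The left side of \eqref{eq:log} therefore equals
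\[
\sum_{n\ge1}\frac{J_n(n/\sigma)}n,\qquad J_n(t)=\Tr(A_n-t)_+-\Tr(A_n'-t)_+.
\]

The dilated cross-section coincides with the sector within distance $n$ of $[0,n]\times\{0\}$. By Green's identity with a cutoff, the difference between $A_n$ and the compression of $G_\alpha$ to $(0,n)$ is a finite sum of products of two Hilbert--Schmidt operators. Their kernels are Green's functions, or gradients of Green's functions, at points a distance $\gtrsim n$ apart. So this difference is $O(e^{-cn})$ in trace norm. After extension by zero, $A_n\to G_\alpha$ and $A_n'\to G_{\pi/2}$ strongly, and $A_n-A_n'\to B$ in trace norm.

By the variational principle,
\[
\Tr\big[\mathbf 1_{(t,\infty)}(A_n')(A_n-A_n')\big]\le J_n(t)\le\Tr\big[\mathbf 1_{(t,\infty)}(A_n)(A_n-A_n')\big].
\]
Thus $J_n(t)$ is uniformly bounded, and it vanishes for $t\ge C$. Because $G_\alpha$ and $G_{\pi/2}$ are injective, both projections tend strongly to the identity as $n\to\infty$ and $t\to0$. In this joint limit $J_n(t)\to\Tr B$. The terms with $n<\log\sigma$ or $n>\sigma/\log\sigma$ contribute $O(\log\log\sigma)$ to the sum. So the sum is $(\Tr B+o(1))\log\sigma$, and comparison with \eqref{eq:log} finishes the proof.
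\end{proof}

\subsection{The triangular prism}
\begin{proof}[Proof of Corollary \ref{cor:prism}]
The formula is Theorem~\ref{thm:slosh}, since $\kappa_N(\pi/2)=1/4\pi$. We compare it with \cite{MSS}. Let $\alpha=\pi/2q$. We have
\[
\frac{\tanh\pi s}{\tanh\alpha s}-1=\sum_{j=1}^{2q-1}\frac{\cosh((\pi-2j\alpha)s)}{\cosh\pi s},\qquad\text{so}\qquad\kappa_N(\alpha)=\frac1{4\pi}\sum_{j=1}^{2q-1}\csc j\alpha.
\]
Use the identity $\int_0^1\arctan(a\sqrt{1-t^2})\,dt=\pi(\sqrt{1+a^2}-1)/2a$ in Theorems 1.5 and 1.6 of \cite{MSS}. The coefficient of $M\sigma$ that they attach to the angle $\alpha$ becomes
\[
\frac1\pi\Big(\sum_{j<q,\ j\text{ odd}}\csc j\alpha+\frac{\mathbf 1_{q\text{ odd}}}2-\frac14-\frac12\sum_{j=1}^{q-1}\tan\frac{j\alpha}2\Big).
\]
Since $\tan(j\alpha/2)=\csc j\alpha-\cot j\alpha$, this equals $\kappa_N(\alpha)$ exactly when
\[
\sum_{j=1}^{q-1}\cot j\alpha=2\sum_{0<j<q,\ j\text{ even}}\csc j\alpha+\mathbf 1_{q\text{ even}}.
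\]
This follows by pairing $j$ with $q-j$, because $\cot j\alpha+\cot(q-j)\alpha=2\csc2j\alpha$.
\end{proof}

\subsection{Discussion}
We have not obtained a power saving for the Steklov problem on a general irrational polyhedron. There the number of charts can grow exponentially, and Lemma~\ref{lem:billiard} has no evident analogue for branching rays. The resulting logarithm is of the same kind as in B\'erard's theorem \cite{Be}. We do not know whether the dependence on the rank in Theorem~\ref{thm:rational} is necessary. We also do not address Conjecture 1.11 of \cite{MSS}, which concerns the matching of individual eigenvalues with quasi-eigenvalues.

\end{document}
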